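\documentclass[journal]{IEEEtran}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathsf{P}}
\newcommand{\NP}{\mathsf{NP}}

\begin{document}

\title{Improving on Greedy Sparse Approximation is Hard}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a least squares problem with condition number $\kappa$, greedy methods match the error of the best $k$-sparse solution using about $k\kappa$ nonzero entries.
Axiotis and Sviridenko conjectured that no efficient method can manage with $O(k\kappa^{1-\gamma})$, which was known only under a small-set expansion hypothesis.
We prove the conjecture assuming only $\cP\neq\NP$, even for constant $\kappa$.
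The same construction shows that the closest vector problem with preprocessing is hard to approximate within $N^{1/2-\varepsilon}$ in rank $N$.
Both exponents are optimal.
\end{abstract}

\section{Introduction}

Finding the best $k$-sparse solution of a least squares problem is intractable in general~\cite{Natarajan}.
However, one can efficiently compete with that solution by using more nonzero entries, and the number needed depends on the conditioning of the matrix.
Throughout, $\|x\|$ is the Euclidean norm and $\|x\|_0$ counts nonzero entries.

\begin{defn}
A matrix $\Phi$ is \emph{$\kappa$-conditioned} if every vector $x$ satisfies
\[
\kappa^{-1}\|x\|^2\leq\|\Phi x\|^2\leq\|x\|^2.
\]
\end{defn}

\begin{prob}
\label{prob.sls}
Given a $\kappa$-conditioned matrix $\Phi$, a vector $y$, a positive integer $k$ and $\epsilon>0$, find a vector $x$ with few nonzero entries such that
\[
\|\Phi x-y\|^2\leq\min_{\|z\|_0\leq k}\|\Phi z-y\|^2+\epsilon.
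\]
\end{prob}

Greedy selection achieves $\|x\|_0=O(k\kappa\log(\|y\|^2/\epsilon))$~\cite{Natarajan,SSZ}.
Axiotis and Sviridenko~\cite{AS} removed the logarithm, and they conjectured that no polynomial-time algorithm improves the linear dependence on $\kappa$.
(These guarantees are usually stated for the condition number restricted to sparse vectors. That number is at most $\kappa$, so our lower bound applies to it as well.)
Foster, Karloff and Thaler~\cite{FKT} had shown that a large surplus of nonzero entries is needed when the conditioning is unrestricted.
Recently, Lin, Mirrokni and Woodruff~\cite{LMW} derived the conjecture from a randomized form of the small-set expansion hypothesis.
We derive it from $\cP\neq\NP$, an assumption that cannot be weakened.

Our reduction resembles in outline the argument by which Bandeira, Dobriban, Mixon and Sawin~\cite{BDMS} proved that the restricted isometry property is hard to certify.
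They begin with a hard question about exact linear dependence among a few columns of an integer matrix.
They then bound how close to dependent the columns can be when the answer is no, and they rescale the matrix so that a numerical oracle detects the difference.
Their bound comes from integer determinants and is exponentially small, which in Problem~\ref{prob.sls} would force $\kappa$ to be exponentially large.
We also turn exact linear constraints into a numerical gap, but we construct integer systems for which the bound is strong enough to give the optimal exponent.

These systems also settle the approximation exponent of a second problem.

\begin{prob}
\label{prob.cvpp}
A lattice $\Lambda$ of rank $N$ is preprocessed, with unlimited computation, into advice of polynomial size.
Given the advice, a target $y$ and a radius $R$, distinguish $\mathrm{dist}(y,\Lambda)\leq R$ from $\mathrm{dist}(y,\Lambda)>g(N)R$.
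\end{prob}

Aharonov and Regev~\cite{AR} solve Problem~\ref{prob.cvpp} in polynomial time for $g(N)=O(\sqrt{N/\log N})$.
Hardness was known for the exact problem~\cite{Micciancio}, for every constant factor~\cite{AKKV}, and for $2^{(\log N)^{1-\varepsilon}}$ under quasipolynomial-time reductions~\cite{KPV}.
Without preprocessing, OpenAI~\cite{OpenAI} recently proved hardness for a polynomial factor, which Song improved to $N^{1/2-\varepsilon}$ (see~\cite{Gao,HS}).
We obtain the factor $N^{1/2-\varepsilon}$ with preprocessing.

Section~II collects the tools we borrow, and Section~III states and proves both results.

\section{A brief review of gap problems and expanders}

A gap problem asks us to distinguish two cases, given the promise that one of them holds.
It is $\NP$-hard if a deterministic polynomial-time map sends satisfiable formulas to one case and unsatisfiable formulas to the other.
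All of our formulas are conjunctions of clauses, each on three distinct variables.
By the PCP theorem~\cite{AroraSafra,ALMSS}, the following is $\NP$-hard for some constant $\xi>0$:

\begin{prob}
\label{prob.sat}
Distinguish satisfiable formulas from formulas in which every assignment violates at least a $\xi$ fraction of the clauses.
\end{prob}

We will encode assignments by tables.
A \emph{table} on a finite set $X$ is a function $\mu\colon X\to\R$, and $\mathbf{1}_z$ denotes the indicator of the point $z$.
The \emph{image} of $\mu$ under a map $\pi$ is the table
\[
(\pi\mu)(w)=\sum_{\pi(z)=w}\mu(z).
\]
Taking images increases neither $\|\cdot\|_0$ nor $\|\cdot\|_1$.

This encoding has some history.
Dinur, Kindler, Raz and Safra~\cite{DKRS} used signed tables with matching images to prove hardness for the closest vector problem, drawing on proof composition~\cite{AroraSafra} and the comparison of planes~\cite{RazSafra}.
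Hair and Sahai~\cite{HS} recently combined such tables with the expanders of Kalev and Ta-Shma~\cite{KT} to match the entries of one table with those of the next.
They obtained optimal hardness for the shortest vector problem and a gap of $N^{1-\varepsilon}$ for the sparsest vector in a nullspace.
We use their matching idea in Lemma~\ref{lem.glue}.
Beyond such a gap, we need stability under errors for Problem~\ref{prob.sls}, and we need a description of all sparse solutions for Problem~\ref{prob.cvpp}.

The following form of lossless expansion will be convenient.

\begin{defn}
A finite family of maps $\pi_s$ on a set $X$ is \emph{$(K,\eta)$-separating} if every $S\subseteq X$ with $|S|\leq K$ has subsets $S_s$ such that $\pi_s$ is injective on $S_s$, and each point of $S$ belongs to $S_s$ for all but at most an $\eta$ fraction of the indices $s$.
\end{defn}

If $S$ is the support of a table $\mu$ and $|S|\leq K$, then
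\begin{align}
\E_s\big\|\mu-\mu|_{S_s}\big\|_1&\leq\eta\|\mu\|_1,\label{eq.mass}\\
\E_s\|\pi_s\mu\|_1&\geq(1-2\eta)\|\mu\|_1.\label{eq.rip}
\end{align}
The first inequality is immediate and implies the second, which is the $\ell_1$ restricted isometry property of expanders~\cite{BGIKS}.
We also use three rules, the first two of which are union bounds.
Applying the same $\pi_s$ to each of $J$ coordinates multiplies $\eta$ by at most $J$.
Composing two families with independent indices adds their values of $\eta$.
Finally, nothing is lost by restricting the domain, by carrying along an extra coordinate unchanged, or by replacing $\pi_s$ with a map through which it factors.

Let $\F$ be the field of prime order $p$, and let $\F[X]_{<n}$ denote the polynomials of degree less than $n$.
The \emph{$r$-jet} of $f$ at $a$ is $(f(a),f'(a),\ldots,f^{(r-1)}(a))$.
The next lemma and its proof are adapted from~\cite{KT}.

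\begin{lem}
\label{lem.jets}
Let $1\leq r\leq n$.
The $r$-jets at any $D$ distinct points of $\F$ form a $(K,\,6n^2K^{1/r}/D)$-separating family on $\F[X]_{<n}$.
\end{lem}

\begin{proof}
Put $h=\lfloor(2K)^{1/r}\rfloor+1\leq3K^{1/r}$.
We may assume $2rhn<D$, since otherwise the claim is vacuous, and so $h,n<p$.
For a polynomial $Q(X,Y_0,\ldots,Y_{r-1})$, write $Q[f]=Q(X,f,\ldots,f^{(r-1)})$.
Suppose $Q$ has degree less than $rhn$ in $X$ and less than $h$ in each $Y_j$.
Then $Q$ has $rhn\cdot h^r>2rhnK$ coefficients, while $\deg Q[f]<2rhn$.
Hence, given $S$ with $1\leq|S|\leq K$, some such $Q_0\neq0$ satisfies $Q_0[f]=0$ for all $f\in S$.

Obtain $Q_{i+1}$ by differentiating $Q_i$ with respect to the $Y_j$ of largest index that occurs in it.
Since $h<p$, this sequence ends in a nonzero polynomial in $X$ alone.
Let $i(f)$ be the least $i$ with $Q_{i+1}[f]\neq0$, and put $f$ in $S_a$ when $Q_{i(f)+1}[f](a)\neq0$.
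This excludes fewer than $2rhn\leq 6n^2K^{1/r}$ points $a$.

Suppose $f,g\in S_a$ have the same jet at $a$.
Then $Q_i[f](a)=Q_i[g](a)$ for every $i$, which forces $i(f)=i(g)=:i$.
Let $Y_j$ be the last variable in $Q_i$.
Differentiating $Q_i[f]=0$ a total of $l\geq1$ times expresses $Q_{i+1}[f]\,f^{(j+l)}$ as a polynomial in $X,f,\ldots,f^{(j+l-1)}$, and the same identity holds for $g$.
By induction, all derivatives of $f$ and $g$ agree at $a$.
Since $n<p$, we get $f=g$.
\end{proof}

We will also need a standard halving argument.

\begin{lem}
\label{lem.delete}
The $m$ maps $z\mapsto z_{-i}$ that delete one coordinate form a $(K,(\log_2K)/m)$-separating family on $\F^m$.
\end{lem}

\begin{proof}
Partition $S$ by the value of a coordinate on which it is not constant.
Flag that coordinate for every point outside one largest class, and recurse on each class.
Each flag at least halves the class of a point, so no point gets more than $\log_2K$ flags.
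If two points differ only in coordinate $i$, then $i$ is flagged for at least one of them.
Take $S_i$ to be the points for which $i$ is not flagged.
\end{proof}

\section{Main results}

\begin{thm}
\label{thm.sls}
For every $\gamma\in(0,1)$, there are arbitrarily large constants $\kappa$ for which the following is $\NP$-hard.
Given a rational $\kappa$-conditioned matrix $\Phi$, a positive integer $k$ and a rational vector $y$ with $\|y\|^2\leq k$, distinguish between:
\begin{itemize}
\item[(a)] some $x$ with $\|x\|_0\leq k$ has $\|\Phi x-y\|^2\leq k/\kappa$;
\item[(b)] every $x$ with $\|x\|_0\leq k\kappa^{1-\gamma}$ has $\|\Phi x-y\|^2>2k/\kappa$.
\end{itemize}
\end{thm}

Suppose an algorithm solved Problem~\ref{prob.sls} with $O(k\kappa^{1-2\gamma})$ nonzero entries.
For large $\kappa$, running it with $\epsilon=k/\kappa$ would distinguish (a) from (b), and so Theorem~\ref{thm.sls} proves the conjecture.
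Since $\|y\|^2/\epsilon\leq\kappa$, allowing a fixed power of $\log(\|y\|^2/\epsilon)$ as an extra factor does not help.

\begin{thm}
\label{thm.cvpp}
Fix $\varepsilon\in(0,1/2)$.
In time polynomial in $n$, one can compute a lattice $\Lambda$ of some rank $N$ and a radius $R$, both depending only on $n$, and map any formula on $n$ variables to a target $y$ with the following property.
If the formula is satisfiable, then $\mathrm{dist}(y,\Lambda)\leq R$, and otherwise $\mathrm{dist}(y,\Lambda)>N^{1/2-\varepsilon}R$.
Thus Problem~\ref{prob.cvpp} with $g(N)=N^{1/2-\varepsilon}$ has no polynomial-time algorithm unless $\NP\subseteq\cP/\mathrm{poly}$.
\end{thm}

Both theorems follow from one construction.
It represents a sparse table on the very large set $\F^m$ by about $p^d$ variables, and it tolerates nearly that many nonzero entries.

\begin{prop}
\label{prop.main}
There is an absolute constant $c$ such that the following holds for every sufficiently large fixed integer $d$.
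Let $m\geq d$, let $p\geq m^{3d}$ be prime, and put
\[
L=p^{2\lceil c\log d\rceil},\qquad N=Lp^d.
\]
Suppose we are given at most $p^2$ linear maps $\theta\colon\F^m\to\F^d$, called \emph{tests}.
In time polynomial in $p$, one can compute integer equations for a subspace $V\subseteq\R^N$, and for each test an integer matrix taking $x\in\R^N$ to a table $x_\theta$ on $\F^d$, such that:
\begin{itemize}
\item[(i)] For every $z\in\F^m$, some $x\in V\cap\{0,1\}^N$ with $\|x\|_0\leq L$ has $x_\theta=\mathbf{1}_{\theta(z)}$ for all $\theta$.
\item[(ii)] If $x\in V$ and $x'\in\R^N$ has $\|x'\|_0\leq p^d/L$, then some table $\mu$ on $\F^m$ with $\|\mu\|_0\leq p^{d-5}$ has
\[
\|\theta\mu-x_\theta\|_1\leq L\|x-x'\|_1\quad\mbox{for all }\theta.
\]
\end{itemize}
\end{prop}

We first deduce the theorems, and then we prove the proposition.
To take jets of a vector, we read it as the coefficients of a polynomial.

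\begin{proof}[Proof of Theorem~\ref{thm.sls}]
We reduce from Problem~\ref{prob.sat}.
Put $\kappa=L^4p^{d+4}$.
Since $L=p^{O(\log d)}$, we can fix a large even $d$, depending only on $\gamma$, so that
\begin{equation}
\label{eq.kappa}
L^2\kappa^{1-\gamma}\leq p^{d-1}.
\end{equation}
Next take a large constant $m$ and a prime $p\in[m^{3d},2m^{3d}]$.
Below, $o(1)$ denotes a quantity that tends to zero as $m\to\infty$, uniformly in the formula.

For $s\in\F$, let $h_s$ be the $(d-1)$-jet at $s$.
Apply Proposition~\ref{prop.main} to the $mp$ tests
\[
\theta_{i,s}(z)=\big(h_s(z_{-i}),z_i\big)\in\F^{d-1}\times\F.
\]
We view a table on $\F^{d-1}\times\F$ as having rows $a\in\F^{d-1}$ and columns $b\in\F$.
For each clause, fix a surjection from $\F$ onto its seven satisfying assignments, so that each column names one of them.

For each of the $B$ ordered $m$-tuples $T=(C_1,\ldots,C_m)$ of clauses, introduce a block of variables $x^T\in\R^N$.
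Let $\mathcal{A}\subseteq\R^{BN}$ be the affine space defined by the following equations:
\begin{itemize}
\item Each $x^T$ lies in $V$, and the entries of each $x^T_\theta$ sum to $1$.
\item If $T$ and $T'$ differ only in position $i$, then for every $s$, their tables for $\theta_{i,s}$ have the same row sums.
\item If, in addition, their $i$th clauses share a variable $v$, then these tables have the same image when each column $b$ is replaced by the value of $v$ that it names.
\end{itemize}
Put $k=BL$.
Given a satisfying assignment, choose for each clause a name of its restriction to that clause.
Each tuple then yields a point of $\F^m$, and (i) gives a zero-one vector in $\mathcal{A}$ with at most $k$ ones.

Let $y$ be the point of $\mathcal{A}$ nearest the origin.
If $\mathcal{A}$ is empty or $\|y\|^2>k$, then the formula is unsatisfiable, and we output a fixed instance of (b), such as $\Phi=I$, $k=1$ and a unit vector with $4\kappa^2$ equal entries.
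Otherwise, let $P$ be the orthogonal projection onto $(\mathcal{A}-y)^\perp$, and take
\[
\Phi=P+\kappa^{-1/2}(I-P).
\]
This matrix is rational and $\kappa$-conditioned.
The equations are integral, so $\Phi$ and $y$ have polynomial bit length and can be computed in polynomial time.
Also,
\[
\|\Phi x-y\|^2=\mathrm{dist}(x,\mathcal{A})^2+\kappa^{-1}\|(I-P)x\|^2,
\]
so a satisfiable formula gives (a).
It remains to show that if (b) fails, then some assignment violates only an $o(1)$ fraction of the clauses.

Suppose then that $\|x'\|_0\leq k\kappa^{1-\gamma}$ and $\|x-x'\|^2\leq2k/\kappa$ for some $x\in\mathcal{A}$.
By \eqref{eq.kappa}, at most a $1/p$ fraction of the blocks of $x'$ have more than $p^d/L$ nonzero entries.
At most a $2/p^2$ fraction of the blocks of $x-x'$ have squared norm above $1/(p^2L^2N)$, and the others have $\ell_1$ norm at most $1/(pL)$.
Thus, for a $1-o(1)$ fraction of the tuples $T$, (ii) gives a table $\mu$ with
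\[
\|\mu\|_0\leq p^{d-5},\qquad\|\theta\mu-x^T_\theta\|_1\leq1/p\quad\mbox{for all }\theta.
\]
In particular, $\|\mu\|_1\geq1-1/p$.

By Lemmas~\ref{lem.jets} and~\ref{lem.delete}, the maps $z\mapsto h_s(z_{-i})$ are $(p^{d-5},\eta)$-separating with
\[
\eta=(d\log_2p)/m+6m^2p^{-4/(d-1)}=o(1).
\]
Let $S_{i,s}$ be the corresponding subsets of the support of $\mu$.
The table $u=\theta_{i,s}(\mu|_{S_{i,s}})$ has at most one nonzero entry in each row.
By \eqref{eq.mass} and Markov's inequality, a $1-o(1)$ fraction of the pairs $(i,s)$ satisfy
\[
\|u\|_1\geq(1-o(1))\|\mu\|_1,\qquad\|x^T_{\theta_{i,s}}-u\|_1\leq o(1)\|\mu\|_1.
\]
For these pairs, the vector $\nu$ of row sums of $x^T_{\theta_{i,s}}$ has $\|\nu\|_1\geq(1-o(1))\|\mu\|_1$, and so
\begin{equation}
\label{eq.rows}
\|x^T_{\theta_{i,s}}-u\|_1\leq o(1)\|\nu\|_1.
\end{equation}
By averaging, we can fix $i$, $s$ and the clauses outside position $i$ so that \eqref{eq.rows} holds for a $1-o(1)$ fraction of the choices $C$ of the $i$th clause.
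Call these clauses good.

Since $x\in\mathcal{A}$, the vector $\nu$ is nonzero and does not depend on $C$.
Likewise, all clauses containing a variable $v$ give the same image $\sigma_v$ on $\F^{d-1}\times\{0,1\}$.
Each row $a$ therefore defines an assignment, which gives $v$ a value maximizing $|\sigma_v(a,\cdot)|$.

For good $C$, let $e_C(a)$ be the contribution of row $a$ to the left-hand side of \eqref{eq.rows}.
If $|\nu(a)|>3e_C(a)$, then row $a$ of $u$ has a single nonzero entry, in some column $b$, of magnitude above $2e_C(a)$.
For each variable $v$ of $C$, we then have $|\sigma_v(a,\cdot)|>e_C(a)$ at the value named by $b$, and $|\sigma_v(a,\cdot)|\leq e_C(a)$ at the other value.
Hence the assignment of row $a$ satisfies $C$.
Now draw $a$ with probability proportional to $|\nu(a)|$.
Each good clause is violated with probability at most $3\sum_ae_C(a)/\|\nu\|_1=o(1)$.
For large $m$, some assignment therefore violates less than a $\xi$ fraction of the clauses.
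Finally, $\kappa\to\infty$ as $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.cvpp}]
Fix $d$ so large that $p^{d/2}/L\geq N^{1/2-\varepsilon}$.
We may assume $n$ is large.
Put $m=n+8\binom{n}{3}$, and take the least prime $p\geq m^{3d}$.
Write points of $\F^m$ as $z=(u,w)$, where $u$ has a coordinate for each variable and $w$ has one for each possible clause.
Reading nonzero elements as true, say that $z$ \emph{violates} a clause $C$ if $w_C\neq0$ and $u$ does not satisfy $C$.
This depends only on a list $z_C$ of four coordinates.

Let $h_s$ be the $(d-4)$-jet at $s\in\F$.
By Lemma~\ref{lem.jets}, these maps are $(2p^{d-5},1/4)$-separating.
Apply Proposition~\ref{prop.main} to the tests
\[
\theta_{C,s}(z)=(h_s(z),z_C),\qquad\theta_s(z)=(h_s(0,w),0).
\]
Given a formula, let $w^*$ be the indicator of its set of clauses.
Require that $x\in V$, that each $x_{\theta_{C,s}}$ vanish wherever the last four coordinates violate $C$, and that each $x_{\theta_s}$ be the indicator of $\theta_s(0,w^*)$.
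This is an integer system $Mx=b$ in which only $b$ depends on the formula.
Take
\[
\Lambda=\{(x,p^dMx):x\in\mathbb{Z}^N\},\quad y=(0,p^db),\quad R=\sqrt{L}.
\]
If the formula is satisfiable, then (i) gives $\mathrm{dist}(y,\Lambda)\leq R$.

Conversely, suppose $\mathrm{dist}(y,\Lambda)\leq N^{1/2-\varepsilon}R$, so that the squared distance is at most $p^d/L$.
Nonzero integers have magnitude at least $1$, so a closest point has $Mx=b$ and $\|x\|_0\leq p^d/L$.
Applying (ii) with $x'=x$ gives a table $\mu$ with $\theta\mu=x_\theta$ for every test.
The restriction of $\mu$ to the points violating $C$ has zero image under every $h_s$, and so it vanishes by \eqref{eq.rip}.
Similarly, \eqref{eq.rip} shows that the image of $\mu$ under $(u,w)\mapsto(0,w)$ equals $\mathbf{1}_{(0,w^*)}$.
Thus the support of $\mu$ contains a point $(u,w^*)$ that violates no clause, and $u$ satisfies the formula.
\end{proof}

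We turn to Proposition~\ref{prop.main}.
From now on, $d$ is large and $K=p^{d-1}$.
The plan is to replace a table on a large vector space by tables on several of its quotients, and to repeat this until every space has dimension at most $d+5$.
The quotients will come from the following families.

\begin{defn}
Subspaces $U_0,\ldots,U_{D-1}$ of an $\F$-vector space $G$ form a \emph{cover} if, for some integer $t\geq2$ and $\eta=1/(12t^2)$, we have $D\geq1/\eta$ and:
\begin{itemize}
\item[(C1)] the maps $\pi_a\colon G\to G/U_a$ are $(K,\eta)$-separating;
\item[(C2)] for each $a$, the maps $G/U_a\to G/(U_a+U_b+U_c)$, indexed by $(b,c)$, are $(K,\eta)$-separating;
\item[(C3)] any $t$ subspaces with distinct indices intersect in $\{0\}$, and any $t+1$ cosets with distinct indices that meet pairwise have a common point.
\end{itemize}
\end{defn}

\begin{lem}
\label{lem.glue}
Given a cover and a positive integer $K_0\leq K/4$, let $x_a$ be tables on $G/U_a$ with $\|x_a\|_0\leq K_0$.
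Suppose that for all $a,b$, the images of $x_a$ and $x_b$ in $G/(U_a+U_b)$ differ by at most $\delta$ in $\ell_1$.
Then some table $\mu$ on $G$ has $\|\mu\|_0\leq3K_0$ and $\|x_a-\pi_a\mu\|_1\leq D^2\delta$ for every $a$.
\end{lem}

\begin{proof}
We first choose a set $S$ to support $\mu$.
Mark every pair $(a,X)$ with $x_a(X)\neq0$, and start with $S=\emptyset$.
As long as some $z\notin S$ has $(a,z+U_a)$ marked for more than half of the indices $a$, add $z$ to $S$ and mark all $D$ of its pairs.
At each stage, at most $K_0D+|S|D/2$ pairs are marked.
By (C1), at least $(1-\eta)|S|D$ are marked as long as $|S|\leq K$.
Hence the process stops with $|S|\leq3K_0$.

Among tables supported in $S$, choose $\mu$ to minimize
\[
\rho=\E_a\|y_a\|_1,\qquad y_a=x_a-\pi_a\mu.
\]
The tables $y_a$ are supported on marked cosets, have at most $K$ nonzero entries, and inherit the pairwise bound $\delta$.
It suffices to prove $\rho\leq\delta/\eta$, so suppose $\delta<\eta\rho$.

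By (C2) and \eqref{eq.mass}, the support of $y_a$ has subsets $R_{abc}$ that inject into $G/(U_a+U_b+U_c)$ and omit $\ell_1$ mass at most $\eta\rho$ on average over $a,b,c$.
For fixed $a,b$, let $R_{ab}$ be the one that omits the least mass, and call that mass $e_{ab}$.
Then $R_{ab}$ injects into $G/(U_a+U_b)$, and $\E\,e_{ab}\leq\eta\rho$.

For real $\tau\neq0$, define the list
\[
L_a^\tau=\{X\in G/U_a:y_a(X)/\tau>1\},
\]
so that $\int|L_a^\tau|\,d\tau=\|y_a\|_1$.
Match $X\in L_a^\tau\cap R_{ab}$ with $Y\in L_b^\tau\cap R_{ba}$ when these cosets meet, that is, when they have the same image in $G/(U_a+U_b)$.
This is a partial bijection.
The images of $y_a|_{R_{ab}}$ and $y_b|_{R_{ba}}$ differ by at most $e_{ab}+e_{ba}+\delta$ in $\ell_1$.
Also, for real $u$ and $v$, the set of $\tau$ with $u/\tau>1\geq v/\tau$ has measure at most $|u-v|$.
Hence the number of unmatched members of $L_a^\tau$, integrated over $\tau$, is at most $2e_{ab}+e_{ba}+\delta$.
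The average of this bound is at most $4\eta\rho$.

Draw $a_0,\ldots,a_t$ independently and uniformly.
Given $X_0\in L_{a_0}^\tau$, let $X_i$ be its match in $L_{a_i}^\tau$.
For $1\leq i<j\leq t$, let $X_{ij}$ be the match of $X_i$ in $L_{a_j}^\tau$.
Say that $X_0$ \emph{succeeds} if the indices are distinct, all of these matches exist, and $X_j,X_{ij}\in R_{a_ja_0a_i}$ for all $1\leq i<j\leq t$.
The cosets $X_j$ and $X_{ij}$ have the same image in $G/(U_{a_0}+U_{a_i}+U_{a_j})$, so success forces $X_j=X_{ij}$.
In that case, $X_0,\ldots,X_t$ meet pairwise.

We now count the choices of $X_0$, integrating over $\tau$ and averaging over the indices.
The total is $\rho$.
Repeated indices account for at most $t^2\rho/D\leq t^2\eta\rho$.
Because the matchings are injective, the other failures account for at most
\[
4t\eta\rho+\tbinom{t}{2}(4\eta\rho+2\eta\rho)\leq4t^2\eta\rho.
\]
Since $5t^2\eta<1/2$, we can fix $\tau$, $a_0,\ldots,a_{t-1}$ and $X_0$ so that success occurs for more than half of the values of $a_t$.
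By (C3), the cosets $X_0,\ldots,X_{t-1}$ have exactly one common point $z$, and $z\in X_t$ whenever success occurs.

Thus $y_a(z+U_a)/\tau>1$ for more than half of the indices $a$.
These pairs are marked, so $z\in S$.
Adding $\tau$ to $\mu(z)$ lowers $\|y_a\|_1$ by $|\tau|$ for these indices, and raises it by at most $|\tau|$ for the others.
This contradicts the minimality of $\rho$.
\end{proof}

We need two kinds of covers.
One reduces the dimension almost to $d$, and the other reduces a large dimension quickly.
For $d+6\leq n\leq m$, define
\[
\begin{array}{lll}
r=d,&n'=n+1-\lfloor(n-d)/3\rfloor&\mbox{if }n\leq d^7,\\[2pt]
r=\lceil(6n)^{1/6}\rceil,&n'=3r^5&\mbox{if }n>d^7,
\end{array}
\]
and put $D=\lceil n^3K^{1/r}\rceil$.
In both cases, $d\leq r\leq n'<n$.
Since $p\geq m^{3d}$, we have $D\leq p$, so we may regard the indices $0,\ldots,D-1$ as distinct elements of $\F$.

\begin{lem}
\label{lem.covers}
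There is a space $G$ with $n\leq\dim G\leq12n$, and subspaces $U_0,\ldots,U_{D-1}$ of codimension at least $r$, with the following properties.
The maps $G\to G/U_a$ are $(K,1/4)$-separating.
Every hyperplane of $G$ contains a subspace $Z$ such that the subspaces $U_a\cap Z$ form a cover and have codimension at most $n'$.
All of these spaces are computable in time polynomial in $p$.
\end{lem}

\begin{proof}
Passing from $U_a$ to $U_a\cap Z$ amounts to carrying along an extra coordinate in $G/Z$.
It therefore suffices to check (C1) and (C2) for the $U_a$, and (C3) for the $U_a\cap Z$.

\emph{Case $n\leq d^7$.}
Put $t=2$ and $e=\lfloor(n-d)/3\rfloor$.
Let $G=\F[X]_{<n}$, let $U_a$ consist of the multiples of $(X-a)^{n-e}$, and let $Z$ be the given hyperplane.
The codimensions are as claimed.

For $l\leq n$, the operator $f\mapsto(l-1)f-(X-a)f'$ on $\F[X]_{<l}$ multiplies $(X-a)^j$ by $l-1-j$.
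Composing $e$ such operators, with $l$ decreasing by one each time, gives a surjection
\[
\Delta_a\colon\F[X]_{<l}\to\F[X]_{<l-e}
\]
whose kernel consists of the multiples of $(X-a)^{l-e}$.
Thus $\Delta_a$ has the same fibers as the $(l-e)$-jet at $a$.
Since $n-3e\geq d$, Lemma~\ref{lem.jets} shows that these maps are $(K,6/n)$-separating for each $l\in\{n,n-e,n-2e\}$.
This gives (C1).

Next, $\Delta_a$ lowers the order of vanishing at any point by at most $e$.
Hence $\Delta_c\Delta_b\Delta_a$ annihilates $U_a+U_b+U_c$.
Identifying $G/U_a$ with the range of $\Delta_a$, we obtain (C2) from the family $\Delta_c\Delta_b$, because $12/n\leq1/48$.

For (C3), take distinct $a,b,c$.
Counting roots gives $U_a\cap U_b=\{0\}$.
Suppose $u_a+u_b+u_c=0$, with each term in the corresponding subspace.
Then $\Delta_au_b=-\Delta_au_c$ has degree less than $n-e$, and it vanishes to order at least $n-2e$ at both $b$ and $c$.
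Since $n\geq3e$, it is zero, and so $u_b=u_c=u_a=0$.
Now if three cosets meet pairwise in points $z_{ab},z_{bc},z_{ca}$, then the cyclic differences of these points give such a relation.
Hence the three points coincide.

\emph{Case $n>d^7$.}
Put $t=2r^2$.
Let $G$ be the space of symmetric polynomials $f(X_1,X_2,X_3)$ of degree less than $r^2$ in each variable.
Then $n\leq\dim G=\binom{r^2+2}{3}\leq r^6\leq12n$.
Let $U_a$ consist of the members of $G$ divisible by $(X_1-a)^r$.
Its codimension is at most $r^5$.
It is also at least $r^2$, since the polynomials $X_1^j+X_2^j+X_3^j$ with $0\leq j<r^2$ remain independent after setting $X_1=a$.

The class of $f$ in $G/U_a$ amounts to its $r$-jet at $X_1=a$.
If we go on to take $r$-jets at $X_2=b$ and $X_3=c$, then by symmetry we annihilate $U_a+U_b+U_c$.
Each step takes jets of at most $r^4$ univariate polynomials of degree less than $r^2$.
Thus Lemma~\ref{lem.jets} gives (C1) and (C2), because $12r^8/n^3\leq1/(48r^4)$ for large $d$.

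We define $Z$ by one round of sum-checking~\cite{LFKN}.
Let the given hyperplane be the kernel of a linear form $\ell$.
Since $f$ is determined by its values on $\{0,\ldots,r^2-1\}^3$, interpolation gives polynomials $w_{jl}$ of degree less than $r^2$ such that
\[
\ell(f)=\sum_{i<r^2}g_f(i),\qquad g_f(X)=\sum_{j,l<r^2}w_{jl}(X)f(X,j,l).
\]
Take $Z=\{f\in G:g_f=0\}$.
Since $\deg g_f<2r^2$, each $U_a\cap Z$ has codimension at most $r^5+2r^2\leq n'$.

It remains to check (C3).
By counting roots, any $r$ of the $U_a$ intersect in $\{0\}$.
Suppose the cosets $f_i+(U_{a_i}\cap Z)$ meet pairwise, where $a_0,\ldots,a_t$ are distinct.
Then all $g_{f_i}$ equal one polynomial $g$, and for all $i,j$,
\begin{equation}
\label{eq.cong}
f_i\equiv f_j\pmod{(X_1-a_i)^r,\ (X_2-a_j)^r}.
\end{equation}
By Hermite interpolation in $X_1$, there is a unique $f$ of degree less than $r^2$ in each variable with $f\equiv f_i$ modulo $(X_1-a_i)^r$ for all $i<r$.
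By uniqueness, $f$ is symmetric in $X_2$ and $X_3$.

For any $j$, \eqref{eq.cong} shows that the remainder of $f-f_j$ modulo $(X_2-a_j)^r$ is divisible by $(X_1-a_i)^r$ for all $i<r$, and so this remainder is zero.
Exchanging $X_1$ and $X_2$ in $f$ therefore gives a polynomial congruent to $f_j$ modulo $(X_1-a_j)^r$ for every $j$.
By uniqueness, that polynomial is $f$.
Hence $f\in G$ and $f-f_j\in U_{a_j}$ for all $j$.
Finally, $g_f(a_j)=g_{f_j}(a_j)=g(a_j)$ at $2r^2+1$ points, so $g_f=g$.
Thus $f$ lies in every coset.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.main}]
A \emph{network of dimension $n$} has nodes $v$, each carrying an $\F$-vector space $G_v$.
An edge between $v$ and $v'$ consists of linear maps $\alpha\colon G_v\to H$ and $\beta\colon G_{v'}\to H$ into a common space.
All spaces $G_v$ and $H$ have dimension at most $n$.
Each test $\theta$ is assigned a node $v$ and a linear map $\psi_\theta\colon G_v\to\F^d$.
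Given tables $x_v$ on the spaces $G_v$, we write $x_\theta=\psi_\theta x_v$.
The \emph{size} of a network is its total number of nodes, edges and tests.

Our networks will be \emph{complete}: for every $z\in\F^m$, one can choose a point in each $G_v$ so that the two maps of every edge agree and every $\psi_\theta$ outputs $\theta(z)$.
We say a network has \emph{loss $\lambda\geq1$} if the following holds for all $\delta\geq0$ and all positive integers $K_0\leq K/\lambda$.
Whenever $\|x_v\|_0\leq K_0$ at every node and $\|\alpha x_v-\beta x_{v'}\|_1\leq\delta$ on every edge, some table $\mu$ on $\F^m$ has
\[
\|\mu\|_0\leq\lambda K_0,\qquad\|\theta\mu-x_\theta\|_1\leq\lambda\delta\quad\mbox{for all }\theta.
\]
We start with the single node $\F^m$ and $\psi_\theta=\theta$, which has loss $1$ and size at most $p^2+1$.
We claim that when $n\geq d+6$, the dimension can be reduced from $n$ to $n'$ while multiplying the size by at most $D^5$ and the loss by at most $D^4$.

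\emph{The new network.}
Take $G$ and $U_a$ from Lemma~\ref{lem.covers}.
By composing with surjections $G\to G_v$, we may assume that every $G_v$ equals $G$.
This preserves completeness and loss.
Embed each edge space in $\F[X]_{<n}$, and let $h_s$ be the $r$-jet at $s$ for $0\leq s<D$.
These maps are $(K,1/4)$-separating by Lemma~\ref{lem.jets}.
The \emph{outputs} of a node are its maps $\psi_\theta$, together with the maps $h_s\alpha$ for all $s$ and all edge maps $\alpha$ at that node.
Each output has rank at most $r$.

Fix an old node $v$, and give it a root cover $\mathcal{C}_0=(U_a\cap Z)_a$ from Lemma~\ref{lem.covers}, using any hyperplane.
For each output $\psi$ of $v$, choose an automorphism $g$ of $G$ with $gU_0\subseteq\ker\psi$.
This is possible because $U_0$ has codimension at least $r$.
By Gaussian elimination, $g=E_1\cdots E_J$, where $1\leq J\leq2(12n)^2\leq D$ and each $E_i$ fixes a hyperplane pointwise.
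Take $Z_i$ inside that hyperplane as in Lemma~\ref{lem.covers}, put $g_i=E_1\cdots E_i$ and $g_0=I$, and define a chain of covers
\[
\mathcal{C}_i=\big(g_{i-1}(U_a\cap Z_i)\big)_a,\qquad1\leq i\leq J.
\]
Since $E_i$ fixes $Z_i$ pointwise, member $a$ of $\mathcal{C}_i$ lies in both $g_{i-1}U_a$ and $g_iU_a$.

The new network has a node $G/U$ for each member $U$ of each cover.
Join any two members $U,U'$ of the same cover by their maps to $G/(U+U')$.
In each chain, join member $a$ of $\mathcal{C}_{i-1}$ to member $a$ of $\mathcal{C}_i$ by their maps to $G/g_{i-1}U_a$.
Member $0$ of $\mathcal{C}_J$ lies in $\ker\psi$, so $\psi$ descends to that node.
Assign each test to its descended map, and replace each old edge by the $D$ edges that compare the descended maps $h_s\alpha$ and $h_s\beta$.

This network has dimension $n'$.
It is complete, as one sees by projecting the old points to the quotients.
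If the old size is $w$, then there are at most $2Dw$ outputs.
Each has at most $D$ covers, and each cover contributes $O(D^2)$ nodes and edges.
The new size is therefore at most $D^5w$.

\emph{Its loss.}
Let $\lambda$ be the old loss.
Consider tables on the new nodes with at most $K_0\leq K/(\lambda D^4)$ nonzero entries each, and with error at most $\delta$ on every edge.
For each cover, Lemma~\ref{lem.glue} gives a table on $G$ with at most $3K_0$ nonzero entries, whose images match the given tables to within $D^2\delta$.
For consecutive covers $\mathcal{C}_{i-1}$ and $\mathcal{C}_i$, the two resulting tables have images within $3D^2\delta$ of each other in every $G/g_{i-1}U_a$.
By \eqref{eq.rip}, they differ by at most $6D^2\delta$.

Let $\mu_v$ be the table obtained from the root cover of $v$.
Summing along the chain of an output $\psi$ shows that $\psi\mu_v$ is within $7D^3\delta$ of the table produced by the descended map.
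For every old edge and every $s$, we thus have
\[
\|h_s(\alpha\mu_v-\beta\mu_{v'})\|_1\leq15D^3\delta,
\]
and \eqref{eq.rip} gives $\|\alpha\mu_v-\beta\mu_{v'}\|_1\leq30D^3\delta$.
The old network now supplies a table $\mu$ with at most $3\lambda K_0$ nonzero entries.
It matches each test of the new network to within $30\lambda D^3\delta+7D^3\delta\leq\lambda D^4\delta$.
This proves the claim.

\emph{Iteration.}
Start with $n=m$, and repeat until $n\leq d+5$.
While $n>d^7$, we have $n'\leq n^{6/7}$ and $D\leq n^4K^{1/r}$.
During these steps, $r$ is at least $d$ and drops by a factor of at least $2$ each time.
The product of their values of $D$ is therefore at most $m^{28}K^{2/d}\leq p^3$.
Once $n\leq d^7$, we have $n'<n$ and $n'-d\leq\frac{2}{3}(n-d)+2$.
Hence only $O(\log d)$ steps remain, each with $D\leq p$.
The final size $w$ and loss $\lambda$ are thus $p^{O(\log d)}$, with an absolute implied constant.
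Choose $c$ so that $L\geq p^5\max(w,\lambda)$.

Let $x$ list the entries of all tables in the final network.
There are at most $wp^{d+5}\leq N$ of these, and we pad to length $N$ with variables required to be zero.
Define $V$ by these requirements and the equations $\alpha x_v=\beta x_{v'}$.
For fixed $d$, the construction takes time polynomial in $p$.
Completeness gives (i).
For (ii), the tables of $x'$ have error at most $2\|x-x'\|_1$ on every edge.
Taking $K_0=p^d/L$, we obtain $\mu$ with $\|\mu\|_0\leq p^{d-5}$ and
\[
\|\theta\mu-x_\theta\|_1\leq(2\lambda+1)\|x-x'\|_1\leq L\|x-x'\|_1.\qedhere
\]
\end{proof}

Theorems~\ref{thm.sls} and~\ref{thm.cvpp} determine exponents, and they leave room for improvements by factors of $\kappa^{o(1)}$ and $N^{o(1)}$.
They also rely on specially constructed inputs.
In particular, the constant $\kappa$ in Theorem~\ref{thm.sls} is large, so the theorem is consistent with the usual recovery guarantees for matrices with small restricted isometry constants.

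\begin{thebibliography}{00}

\bibitem{Natarajan}
B.K. Natarajan,
Sparse approximate solutions to linear systems,
SIAM J. Comput. 24 (1995) 227--234.

\bibitem{SSZ}
S. Shalev-Shwartz, N. Srebro, T. Zhang,
Trading accuracy for sparsity in optimization problems with sparsity constraints,
SIAM J. Optim. 20 (2010) 2807--2832.

\bibitem{AS}
K. Axiotis, M. Sviridenko,
Sparse convex optimization via adaptively regularized hard thresholding,
J. Mach. Learn. Res. 22 (2021).

\bibitem{FKT}
D. Foster, H. Karloff, J. Thaler,
Variable selection is hard,
Proc. COLT (2015).

\bibitem{LMW}
H. Lin, V. Mirrokni, D.P. Woodruff,
The condition-number barrier in sparse least squares,
arXiv:2608.02588.

\bibitem{BDMS}
A.S. Bandeira, E. Dobriban, D.G. Mixon, W.F. Sawin,
Certifying the restricted isometry property is hard,
IEEE Trans. Inform. Theory 59 (2013) 3448--3450.

\bibitem{AR}
D. Aharonov, O. Regev,
Lattice problems in NP $\cap$ coNP,
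J. ACM 52 (2005) 749--765.

\bibitem{Micciancio}
D. Micciancio,
The hardness of the closest vector problem with preprocessing,
IEEE Trans. Inform. Theory 47 (2001) 1212--1215.

\bibitem{AKKV}
M. Alekhnovich, S. Khot, G. Kindler, N.K. Vishnoi,
Hardness of approximating the closest vector problem with pre-processing,
Proc. FOCS (2005).

\bibitem{KPV}
S. Khot, P. Popat, N.K. Vishnoi,
$2^{\log^{1-\varepsilon}n}$ hardness for the closest vector problem with preprocessing,
Proc. STOC (2012).

\bibitem{OpenAI}
OpenAI,
Ten advances in mathematics and theoretical computer science,
Chapter~7 (2026).

\bibitem{Gao}
S. Gao,
Mathematics and efficiency of Song's CVP hardness reduction,
arXiv:2610.39211.

\bibitem{HS}
I.M. Hair, A. Sahai,
Resolving the hardness of approximation factor for the Euclidean shortest vector problem and more,
arXiv:2612.12869.

\bibitem{AroraSafra}
S. Arora, S. Safra,
Probabilistic checking of proofs: A new characterization of NP,
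J. ACM 45 (1998) 70--122.

\bibitem{ALMSS}
S. Arora, C. Lund, R. Motwani, M. Sudan, M. Szegedy,
Proof verification and the hardness of approximation problems,
J. ACM 45 (1998) 501--555.

\bibitem{DKRS}
I. Dinur, G. Kindler, R. Raz, S. Safra,
Approximating CVP to within almost-polynomial factors is NP-hard,
Combinatorica 23 (2003) 205--243.

\bibitem{RazSafra}
R. Raz, S. Safra,
A sub-constant error-probability low-degree test, and a sub-constant error-probability PCP characterization of NP,
Proc. STOC (1997).

\bibitem{KT}
I. Kalev, A. Ta-Shma,
Unbalanced expanders from multiplicity codes,
Proc. RANDOM (2022).

\bibitem{BGIKS}
R. Berinde, A.C. Gilbert, P. Indyk, H. Karloff, M.J. Strauss,
Combining geometry and combinatorics: A unified approach to sparse signal recovery,
Proc. Allerton (2008).

\bibitem{LFKN}
C. Lund, L. Fortnow, H. Karloff, N. Nisan,
Algebraic methods for interactive proof systems,
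J. ACM 39 (1992) 859--868.

\end{thebibliography}
\end{document}
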